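\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\head}[1]{\par\vspace{24pt}\noindent{\large\bf #1}\par\nopagebreak}
\newcommand{\para}[1]{\par\vspace{12pt}\noindent{\bf #1}\ }
\newcommand{\QED}{\ {\bf QED}}

\begin{document}

\title{\bf $R$-diagonal matrices: universality \\ at the edge of the single ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\head{Introduction}
\vspace{10pt}

The Haar unitary matrix $U$ and the Ginibre matrix $G_n$ are two non-Hermitian random matrices whose eigenvalue distributions are known explicitly. Nica and Speicher \cite{NS} showed that their large $n$ limits belong to one class, that of the $R$-diagonal elements, and that this class absorbs multiplication by free elements. A general member of the class is modeled by a product $UP$, where $P$ is a fixed $n\times n$ matrix. According to the single ring theorem \cite{GKZ}, the eigenvalues of $UP$ fill the annulus
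\[
\bigl(\tr (P^*P)^{-1}\bigr)^{-1/2}\ \le\ |z|\ \le\ \bigl(\tr P^*P\bigr)^{1/2}, \tag{I}
\]
where $\tr$ is the normalized trace.

The problem treated here is what happens at the boundary of this annulus. For $G_n$ the answer is classical. The eigenvalues near a point of the unit circle converge to a determinantal process, and the spectral radius equals
\[
1+\sqrt{\frac{\gamma_n}{4n}}+\frac{\zeta_n}{\sqrt{4n\gamma_n}},
\qquad \gamma_n=\log\frac{n}{2\pi}-2\log\log n, \tag{II}
\]
where $\zeta_n$ converges to a Gumbel variable. Whether these laws hold for $UP$ with general singular values has, as far as we know, remained open. The best estimate we know of says that the spectral radius exceeds the outer radius in (I) by at most $O(n^{-1/6}\log n)$ \cite{BG}.

Our main result (Theorem 1.4) shows that the laws do hold, and in a strong sense. Suppose that $P$ has bounded norm, that $\tr P^*P=1$, and that the variance of $P^*P$ is bounded away from zero. Put
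\[
N\ =\ \Bigl\lceil \frac{n}{\tr (P^*P)^2-1}\Bigr\rceil . \tag{III}
\]
If $\delta=o(n^{-2/5})$, then $UP$ and the $N\times N$ Ginibre matrix can be coupled so that, with probability tending to one, they have {\em exactly the same} eigenvalues in the region $|z|^2>1-\delta$. The exponent $2/5$ is optimal. The Gumbel laws for the spectral radius and for the rightmost eigenvalue follow, as does the universality of the correlation functions at the edge. There are corresponding statements for the inner edge of the ring and for sums of Haar unitaries.

The method is to use unitary invariance, an analogue of the absorption property of \cite{NS} for matrices of finite size. A matrix in the class absorbs the unitary factor of its Schur decomposition, and also that of its Gram--Schmidt decomposition. Comparing the two triangular forms, we get an exact rule for producing the eigenvalues from the Gram--Schmidt lengths of the columns (Theorem 1.10). The rule is the same for all matrices in the class, of all sizes. Invariance also shows that each squared length is a random average of bounded numbers, and such averages are close to Gaussian. No resolvent or least singular value estimate is needed.

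The results are stated in Section 1, and Section 2 lists the standard facts that we use. The exact rule is proved in Section 3. Sections 4 and 5 study the Gram--Schmidt lengths. Section 6 proves the main theorem and its optimality, and Section 7 gives a moment bound needed for the correlation functions.

\head{1. Statement of the results}

\para{1.1 Basic definitions}
Throughout, $U$ and $V$ are independent Haar distributed $n\times n$ unitary matrices. The Ginibre matrix $G_N$ has size $N\times N$ and independent standard complex Gaussian entries, scaled to have variance $1/N$. For a square matrix $P$ we put
\[
m_k=m_k(P)=\tr (P^*P)^k .
\]

{\bf Bi-invariance} A random matrix $X$ is {\em bi-invariant} if $W_1XW_2$ has the same law as $X$ for all fixed unitaries $W_1,W_2$. The matrices $U$, $G_N$ and $UPV$ are examples. Since $UPV$ is conjugate to $VUP$, and $VU$ is Haar distributed, the eigenvalues of $UPV$ and of $UP$ have the same law.

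{\bf Configurations} A configuration is a finite multiset of complex numbers. For a square matrix $M$ and $t>0$, let $\Lambda_t(M)$ be the configuration of the eigenvalues $\lambda$ of $M$ with $|\lambda|^2>t$. The spectral radius of $M$ is denoted by $\rho(M)$.

{\bf Total variation} For random objects $\xi,\eta$ with values in the same space we put $\dtv(\xi,\eta)=\sup_A|\Prob(\xi\in A)-\Prob(\eta\in A)|$. This is the least value of $\Prob(\xi\ne\eta)$ over all couplings.

\para{1.2 $R$-diagonal elements and matrices}
In a tracial $C^*$-probability space, let $u$ be a Haar unitary which is $*$-free from $p$. By \cite[Theorem 1.5 and Proposition 1.7]{NS}, the element $up$ is $R$-diagonal, and its $*$-distribution is encoded by a {\em determining series} $\sum_k\alpha_kz^k$ that depends only on the distribution of $p^*p$. In terms of the moments $m_k$ of $p^*p$, the first two coefficients are
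\[
\alpha_1=m_1,\qquad \alpha_2=m_2-2m_1^2 .
\]
The matrix $UP$ is the finite dimensional counterpart of $up$. Our results say that its outer edge depends on these two coefficients alone: the radius is $\sqrt{\alpha_1}$, and the size in (III) is $n\alpha_1^2/(\alpha_1^2+\alpha_2)$, rounded up. The circular element has $\alpha_2=0$, which gives $N=n$. The Haar unitary has $\alpha_2=-\alpha_1^2$. It is the degenerate case in which the ring shrinks to a circle, and it has to be excluded.

\para{1.3 Earlier work}
The single ring phenomenon was predicted by Feinberg and Zee \cite{FZ}, and the limiting measure was computed by Haagerup and Larsen \cite{HL}. Convergence to it was proved by Guionnet, Krishnapur and Zeitouni \cite{GKZ}, under technical hypotheses which were later removed \cite{RV,HZ}. Guionnet and Zeitouni \cite{GZ} proved convergence of the support, and Benaych-Georges \cite{BG} obtained the rate quoted in the introduction. Bao, Erd\H{o}s and Schnelli \cite{BES} proved the local law on the optimal scale in the interior of the ring. Exact formulas for the one-point density are given in \cite{WF,AK}.

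Limit laws at the edge have been known for bi-invariant matrices with determinantal eigenvalues, such as Ginibre matrices, their products, and truncated unitaries \cite{FH,Ri,AB,JQ}. For matrices with independent entries, edge universality is due to Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}, and the Gumbel laws to Cipolloni, Erd\H{o}s and Xu \cite{CEX}. Neither group of results applies to $UP$ with prescribed singular values.

\vspace{10pt}
Here is the main result. It leaves some tolerance in the values of $m_1$ and $m_2$, which is useful when $P$ is random.

\para{1.4 Theorem}
For every $K\ge1$ there is a constant $C$ with the following property. Let $n\ge2$ and $N$ be integers with $1/K\le n/N\le K$, and let $\sqrt{(\log n)/n}\le\delta<1$. Let $P$ be an $n\times n$ matrix such that
\[
\|P\|^2\le K,\qquad |m_1-1|\le\delta^2,\qquad \Bigl|m_2-1-\frac nN\Bigr|\le\delta . \tag{1.1}
\]
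Then
\[
\dtv\bigl(\Lambda_{1-\delta}(UP),\ \Lambda_{1-\delta}(G_N)\bigr)\ \le\ C\,n\,\delta^{5/2}. \tag{1.2}
\]

The region in question contains on the order of $n\delta$ eigenvalues. Thus (1.2) identifies the joint law of the outermost $o(n^{3/5})$ eigenvalues, all around the circle. In general one cannot go further:

\para{1.5 Proposition}
For even $n$, let $P$ be $\sqrt2$ times an orthogonal projection of rank $n/2$, so that (1.1) holds with $N=n$. If $\delta=\delta_n<1$ satisfies $n\delta^{5/2}\to\infty$, then the left-hand side of (1.2) tends to $1$.

\para{1.6 Corollary}
Let $P_n$ be $n\times n$ matrices with $\sup_n\|P_n\|<\infty$ and $\liminf_n(m_2-m_1^2)>0$. Put
\[
X_n=\frac{UP_n}{\sqrt{m_1}},\qquad N=\Bigl\lceil\frac{n\,m_1^2}{m_2-m_1^2}\Bigr\rceil .
\]
Then the following hold as $n\to\infty$.

$1^o$ With $\gamma_N$ as in (II), for every $x\in\R$,
\[
\Prob\Bigl(\rho(X_n)\le1+\sqrt{\frac{\gamma_N}{4N}}+\frac{x}{\sqrt{4N\gamma_N}}\Bigr)\ \longrightarrow\ e^{-e^{-x}} .
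\]

$2^o$ The same limit holds for the largest real part of an eigenvalue of $X_n$, with $\gamma_N$ replaced by $\frac12\bigl(\log N-5\log\log N-\log(2\pi^4)\bigr)$.

$3^o$ As $\lambda$ runs over the eigenvalues of $X_n$, the points $\sqrt N(\lambda-1)$ converge in law to the determinantal process with kernel
\[
\frac1{2\pi}\exp\Bigl(z\bar w-\frac{|z|^2+|w|^2}2\Bigr)\operatorname{erfc}\Bigl(\frac{z+\bar w}{\sqrt2}\Bigr).
\]
For every $k$, their $k$-point correlation measure converges vaguely to that of the limit.

\para{Proof}
The three statements are known for $G_N$. See \cite{Ri} for $1^o$, \cite{Be,CESX} for $2^o$, and \cite{FH,BS} for $3^o$.

Since $m_2\le\|P_n\|^2m_1$, the numbers $m_1$ are bounded away from zero. Also $m_2/m_1^2-1-n/N=O(1/n)$. Hence for large $n$ Theorem 1.4 applies to $P_n/\sqrt{m_1}$, with $\delta=n^{-9/20}$ and a fixed $K$. The bound (1.2) is then $Cn^{-1/8}$. For each fixed $x$ and large $n$, the events in $1^o$ and $2^o$ are determined by $\Lambda_{1-\delta}$. So is the restriction of the process in $3^o$ to any fixed compact set. This transfers the three limit laws from $G_N$ to $X_n$.

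Finally, by Lemma 7.1 below, the number of rescaled points in a compact set has bounded moments of all orders. Convergence in law therefore implies convergence of the correlation measures.\QED

\vspace{10pt}
Note that the singular values of $P_n$ are not required to have a limiting distribution, or any regularity.

\para{1.7 Application}
Suppose that in Corollary 1.6 we also have $\sup_n\|P_n^{-1}\|<\infty$. The matrices $P_n^{-1}$ then satisfy the hypotheses of the corollary, because $w\mapsto1/w$ is bi-Lipschitz on compact subsets of $(0,\infty)$. Moreover $(UP_n)^{-1}$ is conjugate to $U^*P_n^{-1}$. So the theorem and the corollary describe the {\em inner} edge of the ring as well, with $\lambda$ replaced by $1/\lambda$ and $m_k$ by $m_{-k}$. In particular the smallest modulus of an eigenvalue has Gumbel fluctuations.

\para{1.8 Application}
Let $P$ be random and independent of $U$. By conditioning on $P$, we see that (1.2) remains true if we add to its right-hand side the probability that (1.1) fails. This covers bi-invariant matrices $X$, since such an $X$ has the law of $UX$.

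As an example, fix $d\ge2$ and let $X=(U_1+\dots+U_d)/\sqrt d$, with independent Haar unitaries $U_i$. Its limiting eigenvalue distribution was established in \cite{BD}. We have $\|X\|^2\le d$. Expanding the products and using invariance under phases gives $\E m_1=1$ and $\E m_2=2-1/d$. Both $m_1$ and $m_2$ are $O(n^{-1/2})$-Lipschitz functions of $(U_1,\dots,U_d)$ for the Hilbert--Schmidt metric. Hence their variances are $O(n^{-2})$, by concentration on the unitary group \cite[Chapter 5]{Me}. With $\delta=n^{-9/20}$, Chebyshev's inequality shows that (1.1) fails with probability $o(1)$. The three limit laws of Corollary 1.6 therefore hold for $X$, with $N=\lceil nd/(d-1)\rceil$.

\vspace{10pt}
We turn to the exact result on which Theorem 1.4 rests.

\para{1.9 Definition}
$1^o$ For a square matrix $M$, let $Y_j(M)$ be the squared distance from the $j$-th column of $M$ to the span of the preceding columns. For $t>0$ put
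\[
\Y_t(M)=\bigl(S,(Y_j(M))_{j\in S}\bigr),\qquad\mbox{where } S=\{j\ |\ Y_j(M)>t\}.
\]

$2^o$ Let $S$ be a finite set of positive integers, and let $y=(y_j)_{j\in S}$ be positive numbers. Put $z_j=\sqrt{y_j}\,e^{i\theta_j}$, where the angles $(\theta_j)_{j\in S}$ have the density
\[
\frac{\bigl|\det[z_j^{-l}]_{j,l\in S}\bigr|^2}{\per[y_j^{-l}]_{j,l\in S}} \tag{1.3}
\]
with respect to the uniform probability measure on the torus. Here $\per$ is the permanent, and (1.3) has integral $1$ because distinct monomials are orthogonal. We denote by $\kappa_{S,y}$ the law of the configuration $\{z_j\ |\ j\in S\}$. For $S=\emptyset$ this configuration is empty.

\para{1.10 Theorem}
Let $X$ be a bi-invariant random matrix and let $t>0$. Then the law of $\Lambda_t(X)$ is $\E\,\kappa_{\Y_t(X)}$. In other words, the eigenvalues with $|\lambda|^2>t$ can be sampled by first sampling $\Y_t(X)$ and then choosing the angles according to (1.3).

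\para{1.11 Corollary}
Let $X$ and $X'$ be bi-invariant, of sizes which need not be equal.

$1^o$ The squared moduli of the eigenvalues of $X$ have, as a multiset, the same law as the numbers $Y_j(X)$.

$2^o$ For all $t>0$ we have $\dtv(\Lambda_t(X),\Lambda_t(X'))\le\dtv(\Y_t(X),\Y_t(X'))$.

\para{Proof}
For $1^o$, let $t\downarrow0$ in the theorem. For $2^o$, note that $\kappa$ depends neither on the matrix nor on its size, and that applying a Markov kernel cannot increase $\dtv$.\QED

\para{1.12 Remark}
For Ginibre matrices, Corollary 1.11.$1^o$ is Kostlan's theorem \cite{Ko}. When the eigenvalues form a rotation invariant determinantal process, Theorem 1.10 corresponds to the representation of that process as a mixture of projection processes \cite[Chapter 4]{HKPV}. The formula for the eigenvalue density in Lemma 3.1 is due to Kieburg and K\"osters \cite{KK}, who used it to relate eigenvalues to singular values. An inequality between the expected logarithms of the moduli and of the $Y_j$ goes back to Dedieu and Shub \cite{DS}. What we add is the rule (1.3) for the eigenvalues outside a disk, and its use to compare matrices of different sizes.

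The argument is specific to the unitary group. It gives no result when $U$ is a Haar orthogonal matrix.

\head{2. Preliminaries on triangular forms and on entropy}

\para{2.1 Two changes of variables}
Let $dM$, $dz$ and $dT$ be the Lebesgue measures on the $n\times n$ complex matrices, on $\C^n$, and on the strictly upper triangular matrices. Put $\Delta(z)=\det[z_a^{\,n-l}]_{a,l=1}^n$. Let $h$ be a nonnegative Borel function on matrices, and $\psi$ a nonnegative Borel function on $\C^n$.

If $h$ is invariant under unitary conjugation, then the Schur decomposition gives
\[
\int h(M)\sum_{\pi\in{\cal S}_n}\psi(\lambda_{\pi(1)},\dots,\lambda_{\pi(n)})\,dM
=c_n\iint h(\diag z+T)\,\psi(z)\,|\Delta(z)|^2\,dT\,dz, \tag{2.1}
\]
where $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $M$. If $h$ is invariant under left multiplication by unitaries, then the Gram--Schmidt decomposition gives
\[
\int h(M)\,dM=c_n'\iint h(\diag z+T)\prod_{j=1}^n|z_j|^{2(n-j)}\,dT\,dz . \tag{2.2}
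\]
The constants $c_n,c_n'$ are positive and depend only on $n$. Both formulas are classical; see e.g. \cite[Chapter 6]{HKPV} and \cite{KK}.

\para{2.2 Relative entropy}
We write $D(\nu\|\nu')$ for the relative entropy, and $\Nor(\mu,s)$ for the Gaussian law with mean $\mu$ and variance $s$. Pinsker's inequality says that $\dtv\le\sqrt{D/2}$.

Let $\F_1,\dots,\F_J$ be $\sigma$-fields such that $Y_1,\dots,Y_{j-1}$ are $\F_j$-measurable for every $j$. The chain rule and the convexity of $D$ give
\[
D\bigl(\law(Y_1,\dots,Y_J)\,\big\|\,\nu_1\otimes\dots\otimes\nu_J\bigr)\le\sum_{j=1}^J\E\,D\bigl(\law(Y_j\,|\,\F_j)\,\big\|\,\nu_j\bigr). \tag{2.3}
\]

Suppose that $Y,\xi$ are real variables in $L^2$, and that $\E f'(Y)=\E f(Y)\xi$ for all $f\in C_c^1(\R)$. Then $Y$ has an absolutely continuous density $p$, with $-p'(y)/p(y)=\E(\xi\,|\,Y=y)$. The Gaussian logarithmic Sobolev inequality \cite{Gr}, followed by Jensen's inequality, gives
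\[
D\bigl(\law(Y)\,\big\|\,\Nor(\mu,s)\bigr)\le\frac s2\ \E\Bigl(\xi-\frac{Y-\mu}s\Bigr)^2. \tag{2.4}
\]
This is a standard route to entropic limit theorems; compare \cite{NPS}.

\para{2.3 Concentration}
If $e$ is a uniform unit vector in $\C^m$, then $x=(|e_1|^2,\dots,|e_m|^2)$ is uniform on the simplex. Let $w_1,\dots,w_m\in[0,K]$ have average $\bar w$. The function $e\mapsto\sum w_i|e_i|^2$ is $2K$-Lipschitz, so L\'evy's lemma \cite[Chapter 5]{Me} gives
\[
\Prob\Bigl(\Bigl|\sum_iw_ix_i-\bar w\Bigr|>s\Bigr)\le2e^{-cms^2/K^2},\qquad s>0, \tag{2.5}
\]
with an absolute constant $c>0$.

\head{3. The proof of Theorem 1.10}
\vspace{10pt}

Let $X$ be bi-invariant, of size $n$. Put $Z_j=\sqrt{Y_j(X)}\,e^{i\theta_j}$, where the $\theta_j$ are uniform and are independent of each other and of $X$. In 3.1--3.3 we assume that $X$ has a density.

\para{3.1 Lemma}
There is a symmetric function $F\ge0$ on $\C^n$, depending only on $|z_1|,\dots,|z_n|$, such that:

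(i) $(Z_1,\dots,Z_n)$ has the density $F(z)\prod_j|z_j|^{2(n-j)}$;

(ii) the eigenvalues of $X$, listed in uniformly random order, have the density $F(z)|\Delta(z)|^2/n!$.

\para{Proof}
After averaging over the unitary group on both sides, we may assume that the density $f$ of $X$ is a bi-invariant function. It then absorbs the unitary factors of both decompositions in 2.1. Put
\[
F(z)=c_n'\int f(\diag z+T)\,dT .
\]
Left multiplication by diagonal unitaries shows that $F$ depends only on the moduli. We have $Y_j(\diag z+T)=|z_j|^2$ when all $z_j\ne0$, and the functions $Y_j$ are invariant under left multiplication by unitaries. So (2.2) gives (i).

By (2.1), the density of the randomly ordered eigenvalues is a constant multiple of $F|\Delta|^2$. It follows that $F$ is symmetric almost everywhere, and we replace it by its symmetrization. The average of $|\Delta|^2$ over the angles is the sum of the $n!$ monomials obtained from $\prod_j|z_j|^{2(n-j)}$ by permuting the variables. Hence $\int F|\Delta|^2\,dz=n!$, which gives (ii).\QED

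\para{3.2 Integrating out some of the angles}
Fix $0\le p\le n$, and write $z=(z',z'')$ with $z'\in\C^p$. For $S\subseteq\{1,\dots,n\}$ with $|S|=p$, put
\[
\Delta_S(z')=\det[z_a^{\,n-l}]_{a\le p,\ l\in S},\qquad
\per_S(z')=\per[\,|z_a|^{2(n-l)}]_{a\le p,\ l\in S}.
\]
Define $\Delta_{S^c}(z'')$ and $\per_{S^c}(z'')$ in the same way, from the last $n-p$ variables and the complement of $S$. Laplace's expansion reads
\[
\Delta(z)=\sum_{|S|=p}\pm\,\Delta_S(z')\,\Delta_{S^c}(z'').
\]
For distinct sets $S$, the polynomials $\Delta_{S^c}$ have no monomial in common. Therefore the average of $|\Delta(z)|^2$ over the angles of $z''$ equals
\[
\sum_{|S|=p}|\Delta_S(z')|^2\,\per_{S^c}(z''). \tag{3.1}
\]

\para{3.3 The case when $X$ has a density}
Let $\phi$ be a bounded measurable function of a configuration. Let $A_p$ be the set of $z$ such that $|z_a|^2>t$ for $a\le p$ and $|z_a|^2\le t$ for $a>p$. By Lemma 3.1(ii) and symmetry,
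\[
\E\,\phi(\Lambda_t(X))=\sum_{p=0}^n\frac1{p!\,(n-p)!}\int_{A_p}\phi(z')\,|\Delta(z)|^2F(z)\,dz .
\]
We average first over the angles of $z''$, by (3.1), and then over those of $z'$. The quotient $|\Delta_S|^2/\per_S$ is the density (1.3), because the factor $\prod_a|z_a|^{2n}$ cancels. Writing $y'=(|z_1|^2,\dots,|z_p|^2)$, we get
\[
\E\,\phi(\Lambda_t(X))=\sum_{p=0}^n\sum_{|S|=p}\frac1{p!\,(n-p)!}\int_{A_p}\kappa_{S,y'}(\phi)\,\per_S(z')\,\per_{S^c}(z'')\,F(z)\,dz .
\]
The set $A_p$ and the functions $F$ and $\kappa_{S,y'}(\phi)$ are invariant under permutations of $z'$ and of $z''$. So the $p!\,(n-p)!$ monomials of the two permanents all contribute equally. We keep one of them, and relabel the variables so that $z'$ is indexed by $S$ and $z''$ by $S^c$. The term corresponding to $S$ becomes
\[
\int\mathbf 1\bigl\{\{j\ |\ |z_j|^2>t\}=S\bigr\}\ \kappa_{S,(|z_j|^2)_{j\in S}}(\phi)\ F(z)\prod_{j=1}^n|z_j|^{2(n-j)}\,dz .
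\]
We sum over $S$ and use Lemma 3.1(i). The result is
\[
\E\,\phi(\Lambda_t(X))=\E\,\kappa_{\Y_t(X)}(\phi). \tag{3.2}
\]

\para{3.4 The general case}
Put $X_\varepsilon=X+\varepsilon G_n$, with $G_n$ independent of $X$. This matrix is bi-invariant and has a density. Its eigenvalues converge to those of $X$ as $\varepsilon\to0$.

We claim that also $Y_j(X_\varepsilon)\to Y_j(X)$ almost surely. Let $r$ be the rank of $X$. Since $X$ has the law of $XV$, its first $r$ columns are almost surely linearly independent. This gives the claim for $j\le r$. For $j>r$ we have $Y_j(X)=0$. In this case $Y_j(X_\varepsilon)$ is at most the squared distance from the $j$-th column of $X_\varepsilon$ to the span of its first $r$ columns, and that distance tends to $0$.

Now let $g\ge0$ be continuous, with compact support in $\{|z|^2>t\}$, and let $\phi(\Lambda)=\exp(-\sum_{\lambda\in\Lambda}g(\lambda))$. Choose $t'>t$ such that $g$ vanishes on $\{|z|^2\le t'\}$ and $t'$ is not an atom of any $Y_j(X)$. The density (1.3) is continuous in $y$. So we can let $\varepsilon\to0$ in the identity (3.2), written for $X_\varepsilon$ at the level $t'$.

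Next let $t'\downarrow t$. The left-hand side does not change, and $\Y_{t'}(X)$ is eventually equal to $\Y_t(X)$. Thus (3.2) holds for $X$, $t$ and all these functions $\phi$. Since the Laplace functional determines the law of a point process, the theorem is proved.\QED

\vspace{10pt}
The same computation yields the correlation measures, which we will need in Section 7.

\para{3.5 Proposition}
Let $X$ be bi-invariant, and let $\psi$ be continuous with compact support in $(\C\setminus\{0\})^k$. Then
\[
\E\sum_{a_1,\dots,a_k\ {\rm distinct}}\psi(\lambda_{a_1},\dots,\lambda_{a_k})
=\sum_{|S|=k}\E\Bigl(\psi\bigl((Z_j)_{j\in S}\bigr)\,\bigl|\det[Z_j^{\,j-l}]_{j,l\in S}\bigr|^2\Bigr). \tag{3.3}
\]

\para{Proof}
Suppose that $X$ has a density. By Lemma 3.1(ii) and (3.1), the left-hand side is
\[
\frac1{(n-k)!}\sum_{|S|=k}\int\psi(z')\,|\Delta_S(z')|^2\per_{S^c}(z'')\,F(z)\,dz .
\]
Replace the permanent by $(n-k)!$ times one of its monomials, and relabel the variables as in 3.3. Dividing $|\Delta_S|^2$ by $\prod_{j\in S}|z_j|^{2(n-j)}$ and using Lemma 3.1(i), we obtain (3.3). The general case follows from the approximation in 3.4, by bounded convergence.\QED

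\head{4. Random averages of bounded numbers}

\para{4.1 Notations}
In this section $w_1,\dots,w_m\in[0,K]$ have average $\bar w$ and variance $\sigma^2=\frac1m\sum_i(w_i-\bar w)^2\ge1/K$. The point $x$ is uniform on the simplex, and
\[
Y=\sum_iw_ix_i,\qquad v=\sum_i(w_i-Y)^2x_i,\qquad \tau=\sum_i(w_i-Y)^3x_i .
\]
Note that $|\tau|\le Kv$. The constants $C$ depend only on $K$, and $m$ is assumed to be large in terms of $K$.

\para{4.2 Lemma}
We have
\[
\|Y-\bar w\|_{L^6}\le Cm^{-1/2},\qquad\|v-\sigma^2\|_{L^6}\le Cm^{-1/2},\qquad\|1/v\|_{L^6}\le C .
\]

\para{Proof}
The first two bounds follow from (2.5), applied to the numbers $w_i$ and $w_i^2$, because $v=\sum_iw_i^2x_i-Y^2$. For the third, put
\[
\theta=\frac1m\sum_i(w_i-\bar w)_+=\frac1m\sum_i(\bar w-w_i)_+\ \ge\ \frac{\sigma^2}{2K}\ \ge\ \frac1{2K^2}.
\]
Let $I_+=\{i\ |\ w_i\ge\bar w+\theta/2\}$ and $I_-=\{i\ |\ w_i\le\bar w-\theta/2\}$. From $\theta\le\theta/2+K|I_\pm|/m$ we get $|I_\pm|\ge m/(4K^3)$.

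If $Y\le\bar w$, then $|w_i-Y|\ge\theta/2$ for $i\in I_+$. Otherwise the same holds for $i\in I_-$. Hence
\[
v\ge\frac{\theta^2}4\min\Bigl(\sum_{i\in I_+}x_i,\ \sum_{i\in I_-}x_i\Bigr).
\]
A sum of $k$ of the $x_i$ has the beta law with parameters $k$ and $m-k$. For $k>6$ its moment of order $-6$ is $\prod_{l=1}^6\frac{m-l}{k-l}$, and this is bounded when $k\ge m/(4K^3)$.\QED

\para{4.3 Lemma}
For all $f\in C_c^1(\R)$ we have $\E f'(Y)=\E f(Y)\xi$, where
\[
\xi=\frac{m(Y-\bar w)}v+\frac\tau{v^2}.
\]

\para{Proof}
Write $x_i=E_i/T$, where the $E_i$ are independent standard exponential variables and $T=\sum_iE_i$. Then $T$ is independent of $x$ and has mean $m$. Replacing $E_i$ by $e^{sw_i}E_i$ moves $x$ along the flow of the vector field
\[
\partial=\sum_ix_i(w_i-Y)\frac{\partial}{\partial x_i}.
\]
It also multiplies the joint density of the $E_i$ by $\exp\sum_i\bigl(E_i(1-e^{-sw_i})-sw_i\bigr)$. The derivative of this factor at $s=0$ is $TY-m\bar w$. So for every $C^1$ function $h$ on the simplex,
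\[
\E\,\partial h=\E\,h\,(TY-m\bar w)=m\,\E\,h\,(Y-\bar w).
\]
A direct computation gives $\partial Y=v$ and $\partial v=\tau$. We take $h=f(Y)/(v+\varepsilon)$ and let $\varepsilon\to0$. Dominated convergence applies, by Lemma 4.2 and the bound $|\tau|\le Kv$.\QED

\para{4.4 Proposition}
If $1/K\le m/N\le K$ and $\mu\in\R$, then
\[
D\bigl(\law(Y)\,\big\|\,\Nor(\mu,1/N)\bigr)\le C\Bigl(\frac1m+\Bigl(\sigma^2-\frac mN\Bigr)^2+m(\bar w-\mu)^2\Bigr).
\]

\para{Proof}
We have
\[
\xi-N(Y-\mu)=N(Y-\bar w)\,\frac{m/N-v}v+\frac\tau{v^2}+N(\mu-\bar w).
\]
By H\"older's inequality and Lemma 4.2, the $L^2$ norm of the first term is at most
\[
CNm^{-1/2}\bigl(m^{-1/2}+|\sigma^2-m/N|\bigr).
\]
The $L^2$ norm of the second term is at most $C$. It remains to apply (2.4) with $s=1/N$.\QED

\head{5. The chain of Schur complements}

\para{5.1 Notations}
In this section $X=UPV$,\ \ $Y_j=Y_j(X)$, and we assume that
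\[
\|P\|^2\le K,\qquad\sigma^2:=m_2-m_1^2\ge1/K . \tag{5.1}
\]
The positive constants $c,C$ depend only on $K$ and may change from line to line.

Let $Q_j$ be the orthogonal projection onto the span of the first $j-1$ columns of $X$. We can write
\[
X^*(1-Q_j)X=0_{j-1}\oplus H_j,
\]
where $H_j$ is positive semidefinite, of size $n_j=n-j+1$. Then $Y_j=(H_j)_{11}$. Put
\[
a_j=\frac1{n_j}\Tr H_j,\qquad b_j=\frac1{n_j}\Tr H_j^2,\qquad\sigma_j^2=b_j-a_j^2 .
\]
Let $\F_j$ be generated by the first $j-1$ columns of $X$ and by the spectra of $H_1,\dots,H_j$. The variables $Y_1,\dots,Y_{j-1}$, $a_j$ and $b_j$ are $\F_j$-measurable.

\para{5.2 Lemma}
Let $w_i$ be the eigenvalues of $H_j$. Given $\F_j$, the pair $\bigl(Y_j,(H_j^2)_{11}\bigr)$ has the law of $\bigl(\sum w_ix_i,\sum w_i^2x_i\bigr)$, with $x$ uniform on the simplex.

\para{Proof}
Let $W$ be a Haar unitary of size $n_j$, independent of $X$. The matrix $X$ absorbs the factor $1_{j-1}\oplus W$, in the sense that $X(1_{j-1}\oplus W)$ has the law of $X$. This substitution does not change the generators of $\F_j$, and it replaces $H_j$ by $W^*H_jW$. The first column of $W$ is a uniform unit vector, so the claim follows.\QED

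\para{5.3 Lemma}
For $j\le n/2$ we have
\[
|a_j-m_1|+|\sigma_j^2-\sigma^2|\le Cj/n . \tag{5.2}
\]
There is a constant $c_0\in(0,1/2]$ such that for $j\le c_0n$ we have $\sigma_j^2\ge1/(2K)$ and
\[
a_{j+1}=a_j-\frac{\sigma_j^2/a_j+\eta_j}{n-j},\qquad\mbox{where }\ \Prob(|\eta_j|>s)\le4e^{-cns^2}\ \mbox{ for } s>0. \tag{5.3}
\]

\para{Proof}
The matrix $0_{j-1}\oplus H_j$ is obtained from $X^*X$ by subtracting a positive semidefinite matrix of rank at most $j-1$. By interlacing of the eigenvalues, $\|H_j\|\le K$ and
\[
0\le nm_k-\Tr H_j^k\le(j-1)K^k,\qquad k=1,2 .
\]
This gives (5.2), and hence the lower bound for $\sigma_j^2$ if $c_0$ is small. For such $j$ we also have $a_j\ge b_j/K\ge1/(2K^2)$. In particular $Y_j>0$ almost surely.

One step of the Gram--Schmidt process gives
\[
\Tr H_{j+1}=\Tr H_j-q_j,\qquad q_j=\frac{(H_j^2)_{11}}{(H_j)_{11}}\in[0,K].
\]
Thus $a_{j+1}-a_j=(a_j-q_j)/(n-j)$. This is the identity in (5.3), with $\eta_j=q_j-b_j/a_j$. Finally,
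\[
a_j\eta_j=\bigl((H_j^2)_{11}-b_j\bigr)-q_j\,(Y_j-a_j).
\]
The tail bound now follows from Lemma 5.2 and (2.5).\QED

\para{5.4 Lemma}
For all $1\le j\le n$,
\[
\Prob(Y_j>m_1-cj/n)\le Ce^{-cj^2/n}.
\]

\para{Proof}
By increasing $C$ we may assume that $j\ge2$ and that $n$ is large.

Suppose first that $j\le c_0n$. For $i<j$ we have $\sigma_i^2/a_i\ge1/(2K^2)$. Outside an event of probability at most $4ne^{-cn}$, we also have $|\eta_i|\le1/(4K^2)$ for all $i<j$. Since $a_1=m_1$, summing (5.3) then gives
\[
a_j\le m_1-\frac{j-1}{4K^2n}\le m_1-\frac j{8K^2n}.
\]
By Lemma 5.2 and (2.5), the probability that $Y_j>a_j+j/(16K^2n)$ is at most $2e^{-cj^2/n}$. Since $j^2/n\le n$, the two error probabilities add up to at most $Ce^{-cj^2/n}$.

Suppose now that $j>c_0n$, and put $j_0=\lfloor c_0n\rfloor$. Then $Y_j$ is at most the squared distance from the $j$-th column to the span of the first $j_0-1$ columns. The law of $X$ is invariant under permutations of the columns, so this squared distance has the law of $Y_{j_0}$. As $j_0\ge c_0j/2$, the claim follows from the first case, after decreasing $c$.\QED

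\head{6. The proofs of Theorem 1.4 and Proposition 1.5}

\para{6.1 Notations}
Assume the hypotheses of Theorem 1.4. The bound (1.2) is trivial if $n\delta^{5/2}\ge1$. It is also trivial for bounded $n$, provided that $C$ is large. So it suffices to work under the assumptions that $\delta\le n^{-1/3}$ and that $n$ is large in terms of $K$.

By (1.1) we have $|\sigma^2-n/N|\le4\delta$. Hence (5.1) holds with $2K$ in place of $K$, and we can use the notations and results of Section 5. Put
\[
Y_j'=Y_j(G_N),\qquad J=\lceil Ln\delta\rceil,\qquad\mu_j=1-\frac{j-1}N,\qquad\Gamma=\bigotimes_{j=1}^J\Nor(\mu_j,1/N).
\]
The constant $L\ge1$ depends only on $K$ and is fixed in the next lemma. Since $J=o(n)$, we have $J\le c_0n$ and $J\le N/2$.

Given the first $j-1$ columns of $G_N$, the projection of the $j$-th column onto their orthogonal complement is a Gaussian vector of dimension $N-j+1$. So the variables $NY_j'$ are independent, and $NY_j'$ has the gamma law with shape parameter $N-j+1$.

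\para{6.2 Lemma}
If $L$ is large enough, then
\[
\Prob\Bigl(\max_{j>J}Y_j>1-\delta\Bigr)+\Prob\Bigl(\max_{j>J}Y_j'>1-\delta\Bigr)\le\frac Cn .
\]

\para{Proof}
Let $c$ be the constant of Lemma 5.4. If $cL\ge2$, then for $j>J$,
\[
m_1-cj/n\le1+\delta^2-cL\delta\le1-\delta .
\]
The first probability is therefore at most $Cn\exp(-cL^2n\delta^2)$. Since $n\delta^2\ge\log n$, this is at most $C/n$ for large $L$.

For $j>J$ the variable $Y_j'$ has mean at most $1-J/N\le1-L\delta/K$. Chernoff's bound for the gamma law gives $\Prob(Y_j'>\E Y_j'+s)\le e^{-Ns^2/4}$ for $0\le s\le1$. We take $s=(L/K-1)\delta$ and sum over $j\le N$. For large $L$ the sum is at most $C/n$.\QED

\para{6.3 Lemma}
We have $D\bigl(\law(Y_1,\dots,Y_J)\,\|\,\Gamma\bigr)\le Cn^2\delta^5$.

\para{Proof}
Let $j\le J$. By (1.1) and (5.2),
\[
|a_j-1|\le C\delta,\qquad|\sigma_j^2-n/N|\le C\delta,\qquad|\sigma_j^2-n_j/N|\le C\delta .
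\]
We apply Proposition 4.4 conditionally on $\F_j$, with a larger constant in place of $K$. Lemma 5.2 allows this. Since $1/n\le C\delta^2$, we get for every $\mu\in\R$:
\[
\E\,D\bigl(\law(Y_j\,|\,\F_j)\,\big\|\,\Nor(\mu,1/N)\bigr)\le C\bigl(\delta^2+n\,\E(a_j-\mu)^2\bigr). \tag{6.1}
\]

It remains to locate $a_j$. For $i\le J$ we have
\[
\frac{\sigma_i^2/a_i}{n-i}=\frac1N+O(\delta/n),\qquad\|\eta_i\|_{L^2}\le Cn^{-1/2}\le C\delta .
\]
So (5.3) gives $\|a_{i+1}-a_i+1/N\|_{L^2}\le C\delta/n$. As $|a_1-1|\le\delta^2$, the triangle inequality yields
\[
\|a_j-\mu_j\|_{L^2}\le\delta^2+CJ\delta/n\le C\delta^2 .
\]
Hence for $\mu=\mu_j$ the right-hand side of (6.1) is at most $C(\delta^2+n\delta^4)\le Cn\delta^4$. We sum over $j\le J$ and use (2.3).\QED

\para{6.4 Lemma}
We have $D\bigl(\law(Y_1',\dots,Y_J')\,\|\,\Gamma\bigr)\le Cn\delta^3$.

\para{Proof}
Fix $j\le J$, and put $k=N-j+1$ and $W=NY_j'$. Since relative entropy is invariant under scaling, we have to compare the law of $W$ with $\Nor(k,N)$. The hypothesis of (2.4) holds for $W$, with $\xi=1-(k-1)/W$. We have
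\[
\E\xi^2=\frac1{k-2},\qquad\E\,\xi(W-k)=1,\qquad\E(W-k)^2=k .
\]
The right-hand side of (2.4) is therefore
\[
\frac12\Bigl(\frac N{k-2}-2+\frac kN\Bigr)=\frac{(j+1)^2}{2N(k-2)}+\frac1N\ \le\ C\delta^2 .
\]
The $Y_j'$ are independent, so it suffices to sum over $j\le J$.\QED

\para{6.5 End of the proof of Theorem 1.4}
Lemmas 6.3 and 6.4 and Pinsker's inequality give
\[
\dtv\bigl((Y_j)_{j\le J},(Y_j')_{j\le J}\bigr)\le C\bigl(n\delta^{5/2}+n^{1/2}\delta^{3/2}\bigr)\le Cn\delta^{5/2}.
\]
Outside the events of Lemma 6.2, the objects $\Y_{1-\delta}(X)$ and $\Y_{1-\delta}(G_N)$ are given by one and the same function of these two vectors. Hence
\[
\dtv\bigl(\Y_{1-\delta}(X),\Y_{1-\delta}(G_N)\bigr)\le Cn\delta^{5/2}+C/n\le Cn\delta^{5/2}.
\]
We apply Corollary 1.11.$2^o$ to the bi-invariant matrices $X=UPV$ and $G_N$. Since the eigenvalues of $UPV$ and $UP$ have the same law, this proves (1.2).\QED

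\para{6.6 Proof of Proposition 1.5}
The left-hand side of (1.2) is nondecreasing in $\delta$. Replacing $\delta$ by $\min(\delta,n^{-3/8})$, we may assume that $n\delta^3\to0$, while still $n\delta^{5/2}\to\infty$. We are then in the setting of 6.1, with $N=n$.

Write $k=j-1$. Here $X/\sqrt2$ is a partial isometry, and for $j\le J$ the matrix $H_j$ is almost surely twice a projection of rank $n/2-k$. So $a_j$ is not random:
\[
a_j=1-\frac k{n-k},\qquad\mu_j-a_j=\frac{k^2}{n(n-k)}\ge0 .
\]
Use (6.1) with $\mu=a_j$, together with (2.3). The relative entropy of $(Y_j)_{j\le J}$ with respect to $\bigotimes_j\Nor(a_j,1/n)$ is at most $Cn\delta^3$, which tends to $0$. By Lemma 6.4 the same is true of $(Y_j')_{j\le J}$ with respect to $\bigotimes_j\Nor(\mu_j,1/n)$.

Put $h(y)=(y-1+\delta)_+$, and consider the statistic $\sum_\lambda h(|\lambda|^2)$, which is a function of $\Lambda_{1-\delta}$. Let $g_j$ be independent standard real Gaussians. By Corollary 1.11.$1^o$ and Lemma 6.2, the laws of the statistic for $UP$ and for $G_n$ are within total variation $o(1)$ of the laws of
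\[
T=\sum_{j\le J}h(a_j+n^{-1/2}g_j)\qquad\mbox{and}\qquad T'=\sum_{j\le J}h(\mu_j+n^{-1/2}g_j),
\]
respectively. As $h$ is $1$-Lipschitz, both sums have variance at most $J/n\le C\delta$.

The function $a\mapsto\E h(a+n^{-1/2}g_1)$ is increasing, and its derivative is at least $1/2$ for $a\ge1-\delta$. When $n\delta/4\le k\le n\delta/2$, we have $a_j\ge1-\delta$ and $\mu_j-a_j\ge\delta^2/16$. Therefore $\E T'-\E T\ge cn\delta^3$. The ratio of this difference to the standard deviations is at least $cn\delta^{5/2}$, which tends to infinity. Chebyshev's inequality now gives $\dtv(T,T')\to1$.\QED

\head{7. Moments of the number of eigenvalues in a small disk}
\vspace{10pt}

The following lemma completes the proof of Corollary 1.6.$3^o$.

\para{7.1 Lemma}
Assume (5.1) and $m_1=1$. Fix $r>0$, and let $\nu$ be the number of eigenvalues of $UP$ in the disk $|z-1|\le r/\sqrt n$. Then for every $k\ge1$, the moment $\E\nu^k$ is bounded by a constant depending only on $K$, $r$ and $k$.

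\para{Proof}
In this proof the constants may depend on $K$, $r$ and $k$. We may assume that $n$ is large, and it suffices to bound the factorial moments of $\nu$. Let $B$ be the disk $|z-1|\le2r/\sqrt n$. Apply (3.3) to $X=UPV$ and to a continuous function $0\le\psi\le1$ which is supported in $B^k$ and equals $1$ when all its arguments lie in the smaller disk.

Consider a set $S$ with $|S|=k$ and largest element $j$. If $Z_i\in B$ for all $i\in S$, then $|\log|Z_i||\le C/\sqrt n$, so the squared determinant in (3.3) is at most $Ce^{Cj/\sqrt n}$. The angles of the $Z_i$ are uniform and independent of $X$. Hence the probability that $Z_i\in B$ for all $i\in S$ is at most
\[
Cn^{-k/2}\,\Prob\bigl(Y_j\ge1-4r/\sqrt n\bigr)\le Cn^{-k/2}e^{-cj^2/n}.
\]
The last inequality follows from Lemma 5.4 when $j$ exceeds a large constant times $\sqrt n$, and it is trivial for the other $j$.

There are at most $j^{k-1}$ such sets $S$. Therefore
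\[
\E\,\nu(\nu-1)\cdots(\nu-k+1)\le\frac C{\sqrt n}\sum_{j=1}^n\Bigl(\frac j{\sqrt n}\Bigr)^{k-1}e^{Cj/\sqrt n-cj^2/n}\le C.\QED
\]

\end{document}
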